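# Curie–Weiss Fluctuations in the Four-Dimensional Ising Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the critical fluctuations of the average magnetization $\bar\sigma$ for the nearest-neighbour Ising model on the four-dimensional torus with $N$ sites. At the critical temperature of $\mathbb Z^4$, a constant multiple of $(N/\log N)^{1/4}\bar\sigma$ converges to the Curie–Weiss law, with density proportional to $e^{-y^4/12}$. We also identify the limit throughout a critical window of width $N^{-1/2}(\log N)^{-1/6}$. This proves the limit law conjectured by Liu, Panis and Slade in the marginal dimension. The same argument gives the equation of state on $\mathbb Z^4$ in a positive field, on both sides of the critical temperature. In particular, the critical magnetization in a field $B$ is asymptotic to a constant times $(B\log(1/B))^{1/3}$.

## 1. Introduction

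Let $L$ be even, $\mathbb T=(\mathbb Z/L\mathbb Z)^4$ and $N=L^4$. The Ising model on $\mathbb T$ is the probability measure on $\{-1,1\}^{\mathbb T}$ given by
$$\mathbb P(\sigma)\propto\exp(\beta\mathcal H+BS),\qquad \mathcal H=\sum_{\text{edges }xy}\sigma_x\sigma_y,\qquad S=\sum_x\sigma_x .$$
Our object of study is $\bar\sigma=S/N$. We write $\beta_c$ for the critical point of $\mathbb Z^4$, and $m(\beta,B)$ for the magnetization on $\mathbb Z^4$.

In the critical Curie–Weiss model, $N^{1/4}\bar\sigma$ converges to a law with density proportional to $e^{-y^4/12}$ [EN]. Deb and Mukherjee [DM] asked how universal this is, and proved it for regular graphs with a spectral gap and degree $\gg\sqrt N\log N$. Prodromidis and Sly [PS] obtained a quartic law for random regular graphs of fixed degree. Tori have neither a large degree nor a spectral gap. Even so, the quartic law is predicted for them precisely in dimensions $d\ge4$, with logarithmic corrections when $d=4$; see [BZ] and [LPS, Conjecture 1.5]. The four-dimensional torus is thus the expected boundary of Curie–Weiss universality.

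Renormalisation group methods establish predictions of this kind for weakly coupled $|\varphi|^4$ models [HT, BBS, MPS, Pk]. They need a small parameter, which the Ising model does not have. For the Ising model on $\mathbb Z^4$, scaling limits are known to be Gaussian [AD], and the mean-field power laws hold up to undetermined logarithms [AG, AF, DP, Pa]. On tori with $d>4$, non-Gaussianity was proved in [LPS] at a point slightly below $\beta_c$.

### 1.1. Main results

For $\theta\in\mathbb R$, let $W_\theta$ have density proportional to $\exp(\theta y^2/2-y^4/12)$. The following theorems hold with the same two constants $a,b\in(0,\infty)$.

**Theorem 1.1.** *Let $B=0$ and $\beta=\beta_c+(\theta+o(1))\,ab^{-1/2}L^{-2}(\log L)^{-1/6}$. As $L\to\infty$,*
$$\Big(\frac{bN}{\log L}\Big)^{1/4}\bar\sigma\ \xrightarrow{\ d\ }\ W_\theta ,$$
*and all moments converge.*

So the torus susceptibility is asymptotic to $b^{-1/2}L^2\sqrt{\log L}\;\mathbb EW_\theta^2$. At $\beta_c$, the ratio $\mathbb E\bar\sigma^4/(\mathbb E\bar\sigma^2)^2$ tends to $\Gamma(1/4)^4/(8\pi^2)$.

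**Theorem 1.2.** *Let $\theta\in\mathbb R$ and $\eta>0$, and let $y>0$ solve $y^3/3-\theta y=\eta$. Then*
$$\lim_{\mu\downarrow0}\ \frac1\mu\, m\Big(\beta_c+\frac{a\theta\mu^2}{|\log\mu|^{2/3}},\ \frac{b\eta\mu^3}{|\log\mu|}\Big)=y .$$
*In particular, $m(\beta_c,B)\sim\big(b^{-1}B\log(1/B)\big)^{1/3}$ as $B\downarrow0$.*

**Remark 1.3.** The cubic equation is the critical form of the Curie–Weiss fixed point equation, and the logarithms are those predicted in [LK]. Letting $\eta\downarrow0$ bounds the spontaneous magnetization by $C(\beta-\beta_c)^{1/2}|\log(\beta-\beta_c)|^{1/3}$. We do not prove the matching lower bound at $B=0^+$.

### 1.2. Proof overview

The first step shows that, for large-scale observables, $\mathcal H$ can be replaced by a multiple of a smooth long-range interaction. The error is smaller than every power of $1/\log L$. We build on the source-switching argument behind the mixing theorem of [AD]. To reach this precision we replace its second moment estimate by an inclusion–exclusion polynomial.

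After the replacement, the cumulants satisfy differential equations of Polchinski type. Their signs are known, so we get alternating diagrammatic bounds, as in the skeleton inequalities of [BFS], but in terms of the renormalised coupling. That coupling is small by [AD], and the equations then determine the logarithms. Hutchcroft [H] used differential equations for moments in a similar spirit for long-range percolation.

These bounds do not reach the critical window. To enter it, we start slightly below the window and add a Curie–Weiss interaction, a perturbation studied in [CJN]. The Lee–Yang theorem gives the quartic law for this model. We then exchange the Curie–Weiss interaction for nearest-neighbour interaction. Three monotonicity estimates show that the nonzero Fourier modes barely react, so the law of $\bar\sigma$ survives the exchange.

### 1.3. Notation and known results

Throughout, $\ell=\log L$ and $t=\beta_c-\beta$. We write $|x|$ for the sup norm, $[x]=\max(1,|x|)$ and $\Lambda_n=\{|x|\le n\}$. Points of $\mathbb T$ are represented in $(-L/2,L/2]^4$. Expectations are $\langle\cdot\rangle$, covariances are $\langle\cdot\,;\cdot\rangle$, and $\lesssim$ hides a constant. We set $\sigma(f)=\sum_xf(x)\sigma_x$, and write $(f,g)$ and $\|f\|$ for the $\ell^2$ inner product and norm. For a list $A$ of vertices, $\sigma_A$ is the product of their spins, and $+$ denotes concatenation of lists.

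For even $n$, let $V_n$ be $(-1)^{n/2-1}$ times the $n$th joint cumulant of the spins at zero field, viewed as a multilinear form. On $\mathbb Z^4$ with $t>0$, set
$$G(x)=\langle\sigma_0\sigma_x\rangle,\quad u_n=V_n(\delta_0,1,\dots,1),\quad \chi=u_2,\quad s=\log\chi,\quad \lambda=\frac{u_4}{\chi^4},\quad \alpha=\frac{\partial_\beta\chi}{\chi^2}.$$
The torus versions are $G^L,u_n^L,\chi^L,\lambda^L$. We write $G_c$ for $G$ at $\beta_c$, and $\bar G(x)=\sum_uG(x+Lu)$. Unless stated otherwise, $V_n$ refers to the torus.

We use the Griffiths, FKG and GHS inequalities, and the results below. A nonnegative field is represented by edges to a ghost vertex $\mathfrak g$.

**(K1)** Every finite ferromagnet at zero field satisfies the following.

- $\langle\sigma_x\sigma_A\rangle\le\sum_{u\in A}\langle\sigma_x\sigma_u\rangle\langle\sigma_{A-u}\rangle$ (the Gaussian inequality [N]).
- For $f\ge0$, $\langle e^{y\sigma(f)}\rangle=\prod_j(1+y^2/y_j^2)$ with $y_j>0$ (Lee–Yang; see [N]).
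- $V_n\ge0$ pointwise [S].
- $V_4(x_1,\dots,x_4)\le2\sum_u\prod_i\langle\sigma_{x_i}\sigma_u\rangle$ (the tree bound [A]).
- Over all real external fields, $\langle\sigma_x;\sigma_y\rangle$ is largest at zero field [DSS].

Expanding the last statement to second order gives, for every real $g$,
$$\langle\sigma_x\sigma_y;\sigma(g)^2\rangle\le2\langle\sigma_x\sigma(g)\rangle\langle\sigma_y\sigma(g)\rangle.\tag{1.1}$$

**(K2)** The infrared bound gives $0\le\hat G(p),\hat G^L(p)\lesssim|p|^{-2}$ and $G_c(x)\lesssim[x]^{-2}$. By the Messager–Miracle-Solé inequalities, $G(|x|_1e_1)\le G(x)\le G(|x|e_1)$, and $\langle\sigma_0\sigma_x\rangle$ decreases in each $|x_i|$. This monotonicity also holds on $\mathbb T$ in a constant field.

**(K3)** With $l=\log(1/t)$ and $t$ small, we have $1/l\lesssim\alpha\le8$ [AG] and $l^{-C}\le\lambda\le2$ [LPS, §1.4]. By [DP] and the bound on $\alpha$,
$$G_c(x)\gtrsim[x]^{-2}/\log(2+|x|),\qquad G(x)\lesssim\exp(-c|x|\sqrt t/l),$$
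and the correlation length is $t^{-1/2+o(1)}$.

**(K4)** Suppose $n$ is at most the correlation length, and the $x_i\in\mathbb Z^4$ are at mutual distances larger than $n$. Then the constant $2$ in the tree bound can be replaced by $C(\sum_{\Lambda_n}G^2)^{-c}$ [AD, Theorem 1.3]. Moreover, $n^{-2}\sum_{\Lambda_n}G_c\lesssim n'^{-2}\sum_{\Lambda_{n'}}G_c$ for $n'\le n$ [AD, §5].

**(K5)** $G^L\le\bar G$, and $\chi-\chi^L\le2\chi^2\sum_{x\in\mathbb T}\bar G(x)^2(\bar G(x)-G(x))$ [LPS, §2].

## 2. Main technical lemmas

A quantity is *moderate* if it is at most $\exp((\log\ell)^A)$ for some constant $A$. It is *negligible* if it is $O(\exp(-(\log\ell)^A))$ for every $A$. The letter $M$ denotes $\exp((\log\ell)^A)$ for some $A\ge2$, so $M$ exceeds every power of $\ell$. Define
$$\mathcal T_M=\{f:\mathbb T\to[0,M]:|f(x)-f(y)|\le M|x-y|/L\},$$
$$J_M=\{\beta:|t|\le ML^{-2},\ \chi^L\le ML^2\}.$$
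We call $\beta$ *decoupled* if $\ell^{10}\le tL^2\le\sqrt L$. For such $\beta$, the torus and $\mathbb Z^4$ are interchangeable, by Lemma 6.1(a).

For $r\le L/4$, let $\varphi$ be the probability mass function proportional to $\prod_i(r-|x_i|)_+$, and let $\varphi_z=\varphi(\cdot-z)$. Put
$$Q=\frac{S^2}{2N},\qquad Y=\frac12\sum_z\sigma(\varphi_z)^2,\qquad X=Y-Q=\frac12\sum_z\sigma(\varphi_z-1/N)^2 .$$
Also put $I_n=V_n(\varphi,\varphi,1,\dots,1)$ and $\mathcal B=\|\bar G*\varphi\|^2$. The infrared bound gives
$$\mathcal B\lesssim\log(L/r)+\chi^2/N,\qquad\|G^L*(\varphi-1/N)\|^2\lesssim\log(L/r).\tag{2.1}$$

Our first lemma replaces the energy by $Y$. It is proved in Section 5.

**Lemma 2.1.** *Fix $M$ and $n_0$. If $L/r$ is a sufficiently large moderate quantity, there is $\kappa\in[0,16]$ such that $\mathcal R=\mathcal H-\kappa Y$ has the following properties for all $\beta\in J_M$.*

*(a) If $h$ is a field with $L^3h\in\mathcal T_M$, then $|\langle\mathcal R\rangle_h-\langle\mathcal R\rangle_0|\le L^2/M$.*

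*(b) For constant $h\in[0,ML^{-3}]$, we have $|\langle\mathcal R;Q\rangle_h|\le N/M$ and $\langle\mathcal R;Y\rangle_h\ge-CN\log(L/r)$.*

*(c) For $1\le n\le n_0$ and $f_i\in\mathcal T_M$, the zero-field joint cumulant of $\mathcal R,\sigma(f_1),\dots,\sigma(f_n)$ is at most $L^{3n+2}/M$ in absolute value.*

Expanding the cumulants that contain $Y$, part (c) gives, for even $n$,
$$\begin{aligned}\partial_\beta V_n(\mathbf f)={}&\kappa\sum_{\{I,I^c\}}\big(V_{|I|+1}(\cdot,\mathbf f_I),V_{|I^c|+1}(\cdot,\mathbf f_{I^c})\big)\\&-\frac\kappa2\sum_zV_{n+2}(\varphi_z,\varphi_z,\mathbf f)+O(L^{3n+2}/M).\end{aligned}\tag{2.2}$$
The first sum is over partitions of $\{1,\dots,n\}$ into two odd parts. In it we replaced $\varphi_z$ by $\delta_z$. By translation invariance and the Lipschitz bound, this costs $M^C(r/L)L^{3n+2}$. In particular,
$$\begin{aligned}\partial_\beta\chi^L&=\kappa\big((\chi^L)^2-\tfrac12I_4\big)+O(L^4/M),\\ \partial_\beta u_4^L&=\kappa\big(4\chi^Lu_4^L-\tfrac12I_6\big)+O(L^{10}/M).\end{aligned}\tag{2.3}$$

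The next two lemmas supply the high-temperature input. They are proved in Section 4.

**Lemma 2.2.** *Suppose $t>0$, and $tL^2$, $1/(tL^2)$ and $L/r$ are moderate. For each even $n\ge4$,*
$$u_n^L\lesssim\lambda^{n/2-1}\chi^{3n/2-2},\qquad I_n\lesssim\lambda^{n/2-1}\chi^{3n/2-4}\mathcal B .$$

**Lemma 2.3.** *There are $a,b\in(0,\infty)$ such that the following hold on $\mathbb Z^4$ as $t\downarrow0$.*

*(a) $\lambda\sim4b/s$ and $\alpha\sim(b/a)(s/2)^{-1/3}$.*

*(b) $\log\alpha$ varies by $O(1/s)$ on $[s,s+1]$.*

*(c) For each integer $j\ge0$, $G(x)\lesssim\chi^{1+j}[x]^{-4-2j}$.*

## 3. Proof of main results

Let either $\mu=(\ell/bN)^{1/4}$ or $\mu\sim\ell^{30}/L$, and put
$$\omega=\frac{b\mu^2}{\ell},\qquad v=N\omega\mu^2,\qquad F_v(\theta)=\log\int e^{v(\theta y^2/2-y^4/12)}dy .$$
In the first case $v=1$, and in the second $v\to\infty$. Both theorems follow from one estimate.

**Proposition 3.1.** *Let $\beta_2=\beta_c+(\theta+o(1))a\mu^2\ell^{-2/3}$. For every $\theta'\ge0$,*
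$$\log\big\langle e^{v\theta'(\bar\sigma/\mu)^2/2}\big\rangle_{\beta_2}=F_v(\theta+\theta')-F_v(\theta)+o(v).$$

*Proof.* Take $M=\exp((\log\ell)^2)$, and take $r,\kappa$ from Lemma 2.1. Define $\beta_1$ by $\chi(\beta_1)=\ell^{-1/4}/\omega$. By (2.1) and Lemma 2.3, $\lambda\mathcal B\lesssim\ell^{-1/2}$ at $\beta_1$.

**Step 1: the starting point.** We claim that $\kappa\sim(b/a)\ell^{-1/3}$, and that at $\beta_1$
$$1/\chi^L=\kappa t+o(\omega),\qquad\chi^L\sim\chi,\qquad\lambda^L\sim2b/\ell.\tag{3.1}$$
At the decoupled point $t=\ell^{10}L^{-2}$, (2.3) and Lemma 2.2 give $\alpha=\kappa(1+O(\ell^{-1+o(1)}))$. This identifies $\kappa$. Since $t=\int_s^\infty e^{-s'}\alpha^{-1}ds'$, Lemma 2.3(b) then gives
$$1/\chi=\kappa t\,(1+O(\ell^{-1+o(1)}))\quad\text{whenever }tL^2=\ell^{O(1)}.$$
In the second case $\beta_1$ is decoupled, and (3.1) follows.

In the first case, $\omega\asymp\ell^{-1/2}L^{-2}$ and $\chi(\beta_1)\asymp\ell^{1/4}L^2$. While $\chi\le\ell^{-1/8}L^2$, (K5) and Lemma 2.3(c) give $\chi^L/\chi=1+O(\ell^{-10})$. From there to $\beta_1$ we integrate (2.3). As long as $\chi^L\ge\chi/2$,
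$$|1/\chi^L-\kappa t|\lesssim\ell^{-7/8+o(1)}L^{-2}+\int\frac{\lambda\mathcal B}{\chi}\,ds\lesssim\ell^{-3/4}L^{-2}.$$
This implies $\chi^L\sim\chi$, so by continuity it holds up to $\beta_1$. Finally, (2.3) and Lemma 2.2 give $|\partial_s\lambda^L|\lesssim\lambda^2\mathcal B$. We integrate this from the decoupled point, over an interval of length $O(\log\ell)$, and obtain (3.1).

**Step 2: adding a Curie–Weiss interaction.** Let $\langle\cdot\rangle_{\beta,\tau}$ be the zero-field measure tilted by $e^{\tau Q}$, where $\tau\ge0$. It is a ferromagnet. It is also a mixture of Ising measures in constant fields $h$, where $h$ given $\sigma$ is $N(\tau\bar\sigma,\tau/N)$.

Work at $\beta_1$, and put $h_0=\ell^{-1/64}(\lambda\chi^3)^{-1/2}$. By Lemma 2.2, $Nu_n^Lh_0^n\lesssim\ell^{C-n/64}$, with $C$ independent of $n$. Fix an even $n_1$ for which this is $o(1)$. In the Lee–Yang product, $V_n(f,\dots,f)/n!=\frac2n\sum_jy_j^{-n}$. Hence, for $f\ge0$,
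$$V_{n_1}(f,\dots,f)\le1\ \Longrightarrow\ \min_jy_j\ge1\ \text{ and }\ V_n(f,\dots,f)\le n!\ \text{ for }n\ge n_1.\tag{3.2}$$
Apply this to $f=h_0$. The function $\Delta(h)=N\chi^Lh^2/2-\log\langle e^{hS}\rangle$ then satisfies
$$\Delta(h)=\frac{Nu_4^Lh^4}{24}\big(1+O(h^2/h_0^2)\big),$$
and $\Delta(h)/h^2$ increases in $|h|$.

Take $\tau=1/\chi^L+(\vartheta+o(1))\omega$ with $\vartheta$ fixed, and write $h=\tau\mu y$. Then $\tau\chi^L\to1$, and
$$\langle e^{\tau Q}\rangle_{\beta_1}=\mu\sqrt{\frac{N\tau}{2\pi}}\int\exp\Big(v(\vartheta+o(1))\frac{y^2}2-\Delta(\tau\mu y)\Big)dy.\tag{3.3}$$
For $|y|\le\ell^{1/16}$ we have $|h|/h_0\lesssim\ell^{-3/64}$, so $\Delta(\tau\mu y)=(1+o(1))vy^4/12$. The monotonicity of $\Delta(h)/h^2$ controls larger $y$. Thus the logarithm of the integral is $F_v(\vartheta)+o(v)$, and the mixing variable $y$ has uniformly sub-Gaussian tails.

Set $\tau_1=\kappa(\beta_2-\beta_1)$ and $\tau_0=\tau_1+\theta'\omega$. By (3.1) these correspond to $\vartheta=\theta$ and $\vartheta=\theta+\theta'$. Therefore
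$$\log\langle e^{\theta'\omega Q}\rangle_{\beta_1,\tau_1}=F_v(\theta+\theta')-F_v(\theta)+o(v),\qquad\langle Q\rangle_{\beta_1,\tau_0}\lesssim N\mu^2.\tag{3.4}$$

**Step 3: the nonzero modes at $\beta_1$.** We show that
$$\langle X\rangle_{\beta_1,0}-\langle X\rangle_{\beta_1,\tau_0}\lesssim\ell^{-1/2}N\mu^2.\tag{3.5}$$
Let $D(h)=\operatorname{Var}_0\sigma(\varphi)-\operatorname{Var}_h\sigma(\varphi)$. The GHS and Griffiths inequalities give
$$\langle X\rangle_0-\langle X\rangle_h\le\tfrac N2D(h),\qquad0\le D(h)\le\chi^2h^2 .$$
The Taylor series of $D$ is $\sum_{j\ge1}(-1)^{j-1}d_jh^{2j}$, with $d_j=I_{2j+2}/(2j)!$.

If $M'$ is a sufficiently large moderate quantity, (3.2) also applies to $f=h_0+(L/M')\varphi$. Since $V_n\ge0$, it follows that $L^2d_jh_0^{2j}$ is moderate, uniformly in $j$. So a Taylor polynomial of degree $d=\ell^{o(1)}$ approximates $D$ within $L^{-2}$ on $|h|\le h_0/2$. On the real segment this polynomial is at most $\ell^CL^{-2}$. By Bernstein's inequality, a polynomial of degree $d$ bounded by $1$ on $[-1,1]$ is bounded by $e$ on the disc of radius $1/d$. Cauchy's estimate now gives $d_j\le\ell^CL^{-2}(2d/h_0)^{2j}$ for all $j$.

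Use this for $j$ beyond a large constant, and Lemma 2.2 for the other $j$. For $|y|\le\ell^{1/16}$ we get
$$D(\tau_0\mu y)\lesssim\lambda\mathcal B\mu^2y^2+\mu^2/\ell .$$
For larger $y$ use $D(h)\le\chi^2h^2$. Averaging over $y$ proves (3.5).

**Step 4: exchanging the interactions.** Consider the region
$$\mathcal D=\{(\beta,\tau):\beta_1\le\beta\le\beta_2,\ 0\le\tau\le\tau_0-\kappa(\beta-\beta_1)\},$$
and the derivative $\partial=\partial_\beta-\kappa\partial_\tau$. It acts by $\partial\langle F\rangle=\langle F;\kappa X+\mathcal R\rangle$.

Suppose $\langle Q\rangle_{\beta,\tau}\le\ell N\mu^2$ at a point of $\mathcal D$. Then $\beta\in J_M$. By Lee–Yang, $S$ is sub-Gaussian, so the mixing field satisfies $|h|\le\ell^CL^{-3}$ outside an event of probability $e^{-\ell^2}$. For such $h$, the means of $Q$ and $Y$ are within $\ell^CL^2$ of their zero-field values. Lemma 2.1(a),(b) and the law of total covariance give
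$$|\langle\mathcal R\rangle_{\beta,\tau}-\langle\mathcal R\rangle_{\beta,0}|\lesssim\frac{L^2}M,\qquad|\langle\mathcal R;Q\rangle_{\beta,\tau}|\le\frac{\ell^CN}M,\qquad\langle\mathcal R;X\rangle_{\beta,\tau}\ge-\ell^{o(1)}N.\tag{3.6}$$
By (1.1) and translation invariance, $\langle Q;X\rangle_{\beta,\tau}\le0$. Hence $\partial\langle Q\rangle\le\ell^CN/M$. Starting from (3.4), continuity shows that $\langle Q\rangle\lesssim N\mu^2$ on the upper edge of $\mathcal D$. Since $\langle Q\rangle$ increases in $\tau$, (3.6) holds on all of $\mathcal D$.

We now have three inequalities:
$$\partial_\tau\langle X\rangle_{\beta,\tau}\le0,\qquad\partial_\beta\langle X\rangle_{\beta,0}\le\ell^{o(1)}N,\qquad\partial\langle X\rangle_{\beta,\tau}\ge-\ell^{o(1)}N.$$
The second follows from (1.1) and (2.1). The third follows from (3.6) and $\operatorname{Var}X\ge0$.

Write $E=\ell^{o(1)}N(\beta_2-\beta_1)$. The first two inequalities bound $\langle X\rangle$ above on $\mathcal D$ by $\langle X\rangle_{\beta_1,0}+E$. The first and third bound it below by $\langle X\rangle_{\beta_1,\tau_0}-E$. Since $\beta_2-\beta_1\asymp\ell^{7/12}\omega$, (3.5) gives
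$$\operatorname{osc}_{\mathcal D}\langle X\rangle\le\ell^{-5/12+o(1)}N\mu^2 .$$

Finally, along the line from $(\beta_1,\tau_1)$ to $(\beta_2,0)$,
$$\partial\log\langle e^{\theta'\omega Q}\rangle_{\beta,\tau}=\langle\kappa X+\mathcal R\rangle_{\beta,\tau+\theta'\omega}-\langle\kappa X+\mathcal R\rangle_{\beta,\tau}.$$
As $\tau_1\asymp\ell^{1/4}\omega$, the total change is at most $\tau_1\operatorname{osc}_{\mathcal D}\langle X\rangle+o(1)\le\ell^{-1/6+o(1)}v+o(1)$. Together with (3.4), this proves the proposition. ∎

### 3.1. Proof of Theorem 1.1

Take $\mu=(\ell/bN)^{1/4}$. By Proposition 3.1, $\langle e^{\theta'(\bar\sigma/\mu)^2/2}\rangle\to\mathbb Ee^{\theta'W_\theta^2/2}$ for all $\theta'\ge0$. Hence $(\bar\sigma/\mu)^2$ converges to $W_\theta^2$ in law and in moments. The law of $\bar\sigma$ is symmetric, so the theorem follows. ∎

### 3.2. Proof of Theorem 1.2

Given $\mu$, choose an even $L$ with $\mu\sim\ell^{30}/L$, so that $\ell\sim|\log\mu|$. Let $\beta_2$ be the inverse temperature in the theorem, and set
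$$\Psi_L(\eta)=v^{-1}\log\langle e^{v\eta\bar\sigma/\mu}\rangle_{\beta_2}.$$
These functions are convex. By Proposition 3.1, $0\le\Psi_L(\eta)\le\eta^2/(2\theta')+C(\theta')$ for every $\theta'>0$. Let $\Psi$ be a subsequential limit. Gaussian integration and Laplace's method give
$$\sup_\eta\Big\{\Psi(\eta)-\frac{\eta^2}{2\theta'}\Big\}=\tfrac34\big((\theta+\theta')_+^2-\theta_+^2\big).$$
By Lee–Yang, $u\mapsto\Psi(\sqrt u)$ is concave and increasing, so this transform determines $\Psi$. The function
$$\eta\mapsto\sup_y\{\eta y+\theta y^2/2-y^4/12\}-\tfrac34\theta_+^2$$
has the same transform. It has the same concavity, because $\eta/y=y^2/3-\theta$ increases with $\eta$. So it equals $\Psi$.

Derivatives of convex functions converge where the limit is differentiable. Hence the torus magnetization in the field $B=(\eta+o(1))\omega\mu$ is $(y+o(1))\mu$.

To pass to $\mathbb Z^4$, keep $B$ fixed and increase $\beta$ from $\beta_1$ to $\beta_2$. Initially $m\le\chi B=o(\mu)$. As long as $m\le(y+1)\mu$, Lemma 6.2 shows that $m$ is within $o(\mu)$ of the torus magnetization, which is at most $(y+o(1))\mu$. Since $m$ is continuous in $\beta$ for $B>0$, this remains true up to $\beta_2$. The critical isotherm is the case $\theta=0$, $\eta=1/3$. ∎

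## 4. Proofs of Lemmas 2.2 and 2.3

In this section $tL^2$ and its inverse are moderate. A *test function* is an element of some $\mathcal T_M$; an example is $N\varphi$. Every quantity has a natural unit, obtained by counting $L^{-1}$ for each spin and $L^4$ for each sum over sites.

We write $A\lessapprox A'$ if $A\le(1+O(\ell^{-\delta}))A'$ up to a negligible multiple of the unit, and $\approx$ if this holds in both directions. The exponent $\delta>0$ may decrease from line to line, but does not depend on $M$. Since $M$ is arbitrary in (2.2), any consequence not involving $r$ or $\kappa$ holds with a negligible error. Estimates for test functions also hold pointwise in one argument, because $z\mapsto V_n(\delta_z,\mathbf f)$ is Lipschitz by translation invariance.

### 4.1. The propagator

Let $\varepsilon=\ell^{-\delta_0}$ be as in Lemma 6.1(c). For decoupled $\beta$, that lemma and (2.2) with $n=2$ give, up to negligible errors,
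$$\kappa=(1+O(\varepsilon))\alpha,\qquad\partial_s\bar G*f=(1+O(\varepsilon))\chi^{-1}\bar G*\bar G*f.\tag{4.1}$$
Every $\beta$ in our range is decoupled for a torus whose side is a moderate multiple of $L$. Applying (4.1) there shows that $\alpha$ varies by a factor $1+O(\varepsilon)$ over the range. Taking $f$ periodic shows that (4.1) holds throughout the range.

Fix a final time $s_1$. For $s\le s_1$ define, using the convolution exponential,
$$f_s^\pm=\exp_*\Big((1\pm C\varepsilon)\int_s^{s_1}\frac{\bar G_{s'}}{\chi_{s'}}ds'\Big)*f,\qquad\phi=\bar G_{s_1}*f .$$
By (4.1), up to negligible errors, $\bar G_s*f_s^+$ decreases in $s$ and $\bar G_s*f_s^-$ increases. In the two exponential series, the terms of order at most $\varepsilon^{-1/2}$ have ratio $1+O(\sqrt\varepsilon)$. The other terms are negligible, because $s_1-s=(\log\ell)^{O(1)}$. Hence
$$\bar G_s*f_s^\pm\approx\phi.\tag{4.2}$$

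### 4.2. Proof of Lemma 2.2

Let $T_n^s(\boldsymbol\phi)$ be the sum over trees with $n$ labelled leaves and internal vertices of degree four. The internal vertices are summed over $\mathbb T$, each internal edge carries $\bar G_s$, and leaf $i$ contributes $\phi_i$ at its neighbour. Let $\lambda_+$ be the maximum of $\lambda$ over $\ell^{20}\le tL^2\le\exp(\ell^{\delta_0/3})$. We prove by induction on even $n\ge4$ that
$$V_n(\mathbf f)\lessapprox\lambda_+^{n/2-1}T_n(\bar G*f_1,\dots,\bar G*f_n).\tag{4.3}$$

Differentiate $V_n^s(\mathbf f_s^+)$ using (2.2). Since $G^L\le\bar G$, the terms with a singleton part are absorbed by the derivatives of the $f_{i,s}^+$. The term containing $V_{n+2}$ is nonpositive.

For the remaining terms, induction and (4.2) give $V_{|I|+1}^s(\cdot,\mathbf f^+_{I,s})\lessapprox\lambda_+^{(|I|-1)/2}\bar G_s*\mathsf t_I$. Here $\mathsf t_I$ is the sum of rooted trees with leaves $\boldsymbol\phi_I$. By (4.1),
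$$\frac d{ds}V_n^s(\mathbf f_s^+)\lessapprox\lambda_+^{n/2-1}\sum_{|I|,|I^c|\ge3}(\mathsf t_I,\partial_s\bar G*\mathsf t_{I^c})=\lambda_+^{n/2-1}\partial_sT_n^s(\boldsymbol\phi).$$

Integrate from a time $s_0$ at which $t_0L^2$ is an arbitrarily large moderate quantity. The functions $\chi_{s_0}f_{i,s_0}^\pm$ have sup and Lipschitz bounds independent of $s_0$. By Lemma 6.1(a), $V_n^{s_0}$ is concentrated on diameters at most $\ell^4t_0^{-1/2}$.

For $n=4$, the initial value is therefore $\lambda(s_0)T_4(\boldsymbol\phi)$, up to a factor $1+O(\ell^{-\delta})$ and an error of $M^C(t_0L^2)^{-1/2}$ units. For $n\ge6$, the bound on $u_n$ in Lemma 6.1(a) makes it at most $M^C(t_0L^2)^{2-n/2}$ units. This proves (4.3).

Since $0\le\hat G\le\chi$, (4.3) gives Lemma 2.2 with $\lambda_+$ in place of $\lambda$. To compare them, put $\lambda^*(s)=\max_{[s-s^{\delta_0/2},s]}\lambda$. Given $\beta$, choose $L$ with $tL^2\asymp\ell^{11}$. Then (2.3), (4.3) and Lemma 6.1(c) give
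$$|\partial_s\lambda|\lesssim s^{-\delta_0}\lambda^*(s).$$
By (K3), $\lambda(s)\exp(s^{1-3\delta_0/4})\to\infty$, so this function attains its running maximum at arbitrarily large times. At any such time $\lambda^*\le2\lambda$, and so its derivative is positive. It is therefore eventually increasing, and $|\partial_s\log\lambda|\lesssim s^{-\delta_0}$. Thus $\lambda_+\approx\lambda$. ∎

### 4.3. Proof of Lemma 2.3

Here $\beta$ is decoupled. We identify $G$, $\bar G$ and $G^L$, and abbreviate $G*f$ to $Gf$.

**Step 1: lower bounds.** Up to negligible errors, we claim that
$$\begin{aligned}V_4(f,g,1,1)&=\lambda\chi^2\big[(Gf,Gg)+O(\ell^{-\delta})\|Gf\|\|Gg\|\big],\\V_6(f,g,1,1,1,1)&=\lambda^2\chi^4\big[(Gf,(4\chi+6G)Gg)+O(\ell^{-\delta})\chi\|Gf\|\|Gg\|\big].\end{aligned}\tag{4.4}$$
The main terms are $\lambda T_4$ and $\lambda^2T_6$, so the upper bounds are (4.3).

For the lower bounds, differentiate $V_n^s(\mathbf f_s^-)$. The singleton terms now contribute a nonnegative amount. Bound the $V_{n+2}$ term by (4.3), pass to Fourier space, and bound each internal edge by $\chi_s$. Its contribution is at most
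$$C\lambda^{n/2}\chi^{n-2}\chi_s^{n/2-2}\|G_s\varphi\|^2\|Gf\|\|Gg\|.$$
Since $\lambda\|G_s\varphi\|^2\lesssim\varepsilon$, its integral fits into the error in (4.4). This settles $n=4$.

For $n=6$, each quadratic term is evaluated using the first line of (4.4). It is used once if $f$ and $g$ lie in the same part, and twice otherwise. The terms sum to $\lambda^2\partial_sT_6^s+O(\ell^{-\delta})\lambda^2\chi^4\chi_s\|Gf\|\|Gg\|$, and integration proves (4.4).

Let $\mathcal C=\chi^{-1}(G\varphi,GG\varphi)\le\mathcal B$. By (4.1), $\partial_s\mathcal B\approx2\mathcal C$. Inserting (4.4) into (2.3) gives
$$\partial_s\log\lambda=-3\lambda\mathcal C+O(\ell^{-\delta}\lambda\mathcal B),\qquad\log\frac\alpha\kappa=-\tfrac12\lambda\mathcal B+O(\ell^{-\delta}\lambda\mathcal B).\tag{4.5}$$

**Step 2: the shape of $G$.** Let $\nu_j=\chi^{-1}\sum_xx_1^jG(x)$, $\xi^2=\nu_2/2$ and $z=\chi/\xi^2$. Testing (4.1) against even powers gives
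$$\partial_s\nu_j=(1+O(\varepsilon))\sum_i\binom ji\nu_i\nu_{j-i}-\nu_j .$$
Thus $\partial_s\log z=O(\varepsilon)$. For $j\ge4$, the ratio $\nu_j/\xi^j$ has derivative at most $C_j-\frac12\nu_j/\xi^j$, by induction on $j$. So $\nu_j\lesssim\xi^j$.

Let $L|p|$ be moderate, and put $y=1-\hat G(p)/\chi$. Testing (4.1) against $1-\cos(p\cdot x)$ gives $\partial_s\log y=1-y+O(\varepsilon)$. The function $y_0=\xi^2|p|_2^2/(1+\xi^2|p|_2^2)$ satisfies the same equation, so $|\log(y/y_0)|$ grows at rate $O(\varepsilon)$. While $\xi^2|p|_2^2\le1/\ell$, it is $O(1/\ell)$ by the fourth moment bound. Hence
$$\hat G(p)/\chi=(1+\xi^2|p|_2^2)^{-1}+O(\ell^{-\delta}).$$

Split the Fourier integral for $\mathcal C$ at $\xi|p|_2=\ell^{\delta/4}$. The outer part is $O(\ell^{-\delta/2}\mathcal B)$, as $\hat\varphi$ suppresses frequencies beyond the moderate range. For the inner part use
$$\int_{\mathbb R^4}(1+|p|_2^2)^{-3}\frac{dp}{(2\pi)^4}=\frac1{32\pi^2}.$$
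This first gives $\partial_s\mathcal B\lesssim z^2+\ell^{-\delta}\mathcal B$. When $\xi=r$ we have $\mathcal B\le\chi^2\|\varphi\|^2\lesssim z^2$. Integrating from that time, we find that for $tL^2\asymp\ell^{11}$,
$$\mathcal B\le\ell^{o(1)}z^2,\qquad\mathcal C\approx\frac{z^2}{32\pi^2}.\tag{4.6}$$

**Step 3: the variation of $z$.** Let $\mathcal L(x)=\sum_uV_4(\varphi_u,\varphi_u,\delta_0,\delta_x)$. By (4.3), $\sum F\mathcal L\lessapprox\lambda\mathcal B\sum F\,(G*G)$ for test functions $F$. By (4.4) this is an approximate equality for $F=1$.

Apply the upper bound to $F=x_1^2/\xi^2$ and to $F=(\ell^{\delta/2}-x_1^2/\xi^2)_+$. With the fourth moment bound, this gives
$$\sum x_1^2\mathcal L(x)\approx\lambda\mathcal B\sum x_1^2(G*G)(x).$$By (2.2), both $\frac12\partial_\beta\log(\chi\nu_2)$ and $\partial_\beta\log\chi$ therefore equal $\kappa\chi(1-\frac12\lambda\mathcal B+O(\ell^{-\delta}\lambda\mathcal B))$. Hence $\partial_s\log z=O(\ell^{-\delta}\lambda\mathcal B)$.

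**Step 4: integration.** Put $g=\lambda z^2$. On each unit interval of $s$, keep $L$, $r$ and $\kappa$ fixed. Then (4.5), (4.6) and Step 3 give, for $0\le u\le1$,
$$\partial_s\log\lambda=-\frac{3g}{32\pi^2}+O(s^{-\delta}g),\qquad\partial_s\log z=O(s^{-\delta}g),$$
$$\log\frac{\alpha(s+u)}{\alpha(s)}=-\frac{ug}{32\pi^2}+O(s^{-\delta}g).$$
The first two equations give $g=\frac{32\pi^2}{3s}(1+O(s^{-\delta}))$, so all the errors are summable. Thus $z$, $s\lambda$ and $s^{1/3}\alpha$ have positive finite limits. This defines $a$ and $b$, and proves (a) and (b). Part (c) follows from $\nu_{2j}\lesssim\chi^j$ and (K2). ∎

## 5. Proof of Lemma 2.1

### 5.1. Currents and backbones

We recall the representation of [A, AF]. A current $\mathbf j$ assigns nonnegative integers to edges and has weight $\prod_eJ_e^{\mathbf j_e}/\mathbf j_e!$. For an even list $A$, let $\mathbf Z^A$ be this weight on currents whose odd-degree vertices are the points of odd multiplicity in $A$. We normalize so that $\mathbf Z^\emptyset$ has mass one. Then $\mathbf Z^A$ has mass $\langle\sigma_A\rangle$, and $\mathbf P^A$ denotes the associated probability measure. Connections use edges with positive current.

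Let two currents live on graphs containing $H$. Let $\mathcal F_T^H$ be the event that every cluster of $(\mathbf j_1+\mathbf j_2)|_H$ contains an even number of points of $T$. The switching lemma states that
$$\mathbf Z^{A_1}\otimes\mathbf Z^{A_2}[F;\mathcal F_T^H]=\mathbf Z^{A_1+T}\otimes\mathbf Z^{A_2+T}[F;\mathcal F_T^H]\tag{5.1}$$
whenever $F$ depends on the currents in $H$ only through their sum. One consequence is
$$V_4(x,u,y,v)=2\,\mathbf Z^{x+u}\otimes\mathbf Z^{y+v}[x\leftrightarrow y].\tag{5.2}$$

To *explore* a current from $u$, inspect the unexplored edges at the present vertex in a fixed order, traverse the first odd one, and repeat. Suppose this produces a trail $\gamma$ from $u$ to $v$ in a graph $D$, with inspected edges $\bar\gamma$. On this event $\mathbf Z_D^A$ induces the measure $\rho_D(\gamma)\mathbf Z^{A+u+v}_{D\setminus\bar\gamma}$ on the remaining edges, where
$$\rho_D(\gamma)=\frac{\prod_{e\in\gamma}\tanh J_e}{\big\langle\prod_{e\in\bar\gamma}(1+\sigma_e\tanh J_e)\big\rangle_{D\setminus\bar\gamma}}.\tag{5.3}$$
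The denominator increases with the couplings, by Griffiths' inequality.

Summing $\rho_D$ over trails stopped at their first visit to $v$ gives $\langle\sigma_u\sigma_v\rangle_D$. If $v$ is a lattice vertex, it is visited at most five times, so the sum over all trails is at most $5\langle\sigma_u\sigma_v\rangle_D$. The *backbone* is obtained by exploring from the first point of $A$ until another is reached, then from the first unused point, and so on.

Let $\sqrt L\le n\le L$ and $|t|\le n^{-2}$. Call a lattice trail from $u$, stopped on the boundary of $u+\Lambda_n$, *thin* if it has at most $n^2\ell^{-20}$ steps. Then, for every $D$,
$$\sum_{\gamma\text{ thin}}\rho_D(\gamma)\le e^{-\ell^8}.\tag{5.4}$$
To see this, delete all edges outside the box and lower $\beta$ to $\beta_c-\ell^{20}n^{-2}$. By (5.3), the weight of a thin trail decreases by at most a constant factor. Now apply the exponential bound in (K3).

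### 5.2. Crossings of annuli

Let $L/R$ be moderate. An *environment* is a finite zero-field ferromagnet that contains $\Lambda_R$ with couplings $\beta$, has no other edges at interior vertices of $\Lambda_R$, and satisfies
$$|t|\le R^{-2},\qquad|\langle\sigma_u\sigma_v\rangle-G_c(u-v)|\le R^{-2}\quad(u,v\in\Lambda_R).$$
An *$\eta$-source*, with $\eta\le1/2$, is a function $f\ge0$ supported outside $\Lambda_R$ such that $|\langle\sigma_u\sigma(f)\rangle-1|\le\eta$ on $\Lambda_R$. Given $f$, a list may end with the symbol $\infty$, and $\mathbf Z^{A+\infty}=\sum_vf(v)\mathbf Z^{A+v}$.

For a large constant $C_0$, put $w(u,v)=C_0[u-v]^{-2}$ and $w(u,\infty)=C_0$. Let $\mathcal W(A)$ be the sum over pairings of $A$ of the product of the weights $w$. It bounds the mass of $\mathbf Z^A$. If $u,u'$ are at distance at least $|u-u'|/10$ from the finite points of $A$, the triangle inequality gives
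$$\mathcal W(A+u+u')\lesssim(|A|+1)[u-u']^{-2}\mathcal W(A).\tag{5.5}$$

Write $\mathbb A(n,n')=\{n\le|x|\le n'\}$. All radii below are powers of two in $[\sqrt L,R)$. Let $q\ge64$, and let $A_1,A_2$ be lists of at most $\ell$ points avoiding $\mathbb A=\mathbb A(n,qn)$. The second current may live on a subgraph containing $\mathbb A$. Call $\mathbb A$ *good* if:

1. neither backbone contains two edge-disjoint crossings of $\mathbb A$;
2. every crossing cluster of $(\mathbf j_1+\mathbf j_2)|_{\mathbb A}$ contains a backbone vertex.

**Lemma 5.1.** $\mathbf Z^{A_1}\otimes\mathbf Z^{A_2}[\mathbb A\text{ is not good}]\le\ell^Cq^{-2}\mathcal W(A_1)\mathcal W(A_2)$.

*Proof.* Put $\mathbb A_1=\mathbb A(2n,4n)$ and $\mathbb A_2=\mathbb A(qn/4,qn/2)$. Every crossing passes through the centre of a box of radius $n$ inside $\mathbb A_1$, and of a box of radius $qn/8$ inside $\mathbb A_2$. For each such box, with centre $u$ and radius $n'$, we discard two events.

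The first is that a backbone contains a thin trail from $u$. The second is that the cluster of $u$ within the box reaches a boundary point $v$ but has fewer than $n'^2\ell^{-20}/5$ vertices. On the second event, switch $T=u+v$. The exploration of $\mathbf j_1$ from $u$ then stays in that cluster until it reaches the boundary, so it is thin. By (5.4), the discarded events have total weight at most $e^{-\ell^7}$, whereas $\mathcal W(A_i)\ge e^{-\ell^3}$.

Now every backbone crossing and every crossing cluster contains at least $cq^2n^4\ell^{-40}$ pairs $(u,v)\in\mathbb A_1\times\mathbb A_2$.

Suppose a backbone contains edge-disjoint trails joining $u$ to $v$ and $u'$ to $v'$. Cut it at these points, and sum over the pieces from last to first. The weight is at most $w(u,v)w(u',v')\mathcal W(A_i+u+u'+v+v')$. By (5.5), the sum over the four points is $O(\ell^2q^2n^8)\mathcal W(A_i)$. Markov's inequality bounds the failure of condition 1.

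Given the backbones, the uninspected currents are independent and sourceless. By (5.1), they connect $u$ to $v$ off the backbones with probability at most $w(u,v)^2$. The expected number of such pairs is $O(n^4)$, and Markov's inequality bounds the failure of condition 2. ∎

A *block* is a union of three consecutive annuli of ratio $q$. It is good if all three are. By parity, a good block has the following properties.

- **(G0)** If each $A_i$ has an even number of points inside, the block is not crossed. Indeed, no backbone crosses its first or last annulus, so none meets the middle one.
- **(G1)** If each $A_i$ is empty or equals $x_i+\infty$ with $x_i$ inside, then every crossing cluster of the block contains the crossing of a backbone. Indeed, it contains a backbone vertex in the middle annulus, and by condition 1 that backbone cannot leave the block between this vertex and its crossing. Likewise, a backbone's crossings of consecutive good blocks are joined within their union.

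**Lemma 5.2.** *Let $A'$ and $A''$ be even lists inside and outside a block, with at most $\ell$ points in all. Restrict currents to the edges inside and outside the block. Then*
$$\big\|\mathbf Z^{A'+A''}|_{\rm in,out}-\mathbf Z^{A'}|_{\rm in}\otimes\mathbf Z^{A''}|_{\rm out}\big\|_{\rm TV}\le\ell^Cq^{-2}\mathcal W(A'+A'').$$
*The same holds with $\mathbf Z^{A'}$ taken on the box bounded by the block.*

*Proof.* Add an independent sourceless current, on the whole graph or on that box. If the sum does not cross the block, exchange the two currents on all clusters meeting the inside. This preserves weights and changes the sources from $(A'+A'',\emptyset)$ to $(A'',A')$. The mass omitted from the first measure is bounded by Lemma 5.1 and (G0). The mass omitted from the product is no larger, by Griffiths' inequality. ∎

### 5.3. Mixing for one arm

From now on, $k$ is an integer with $(\log\ell)^2\le k\le(\log\ell)^{O(1)}$.

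**Lemma 5.3.** *Let $H=\mathbb A(n,2^{k^{18}}n)$. There are probability measures $\mathsf I^x$, for $|x|<n$, with the following property. For every environment and every $2^{-k^4}$-source, there is a probability measure $\mathsf O$ such that, for all $|x|<n$,*
$$\big\|\mathbf P^{x+\infty}|_{\rm in,out}-\mathsf I^x\otimes\mathsf O\big\|_{\rm TV}\lesssim e^{-k}.$$

*Proof.* Put $q=2^{k^4}$, $K=k^3$, $\Theta=4K^4$ and $m=k\Theta$.

**Step 1: scales.** Let $Z(n)=n^2G_c(ne_1)$. Given $j_0\lesssim\ell$, maximize $Z(2^j)2^{-|j-j_0|/K}$ over $j$. By (K2) and (K3), the maximizer satisfies $|j-j_0|\lesssim K\log\ell=o(k^4)$. We can therefore choose $n_1<\dots<n_{4m}$, separated from each other and from the ends of $H$ by factors at least $q^{10}$, such that
$$G_c(u)\lesssim Z(n_i)|u|^{-2}\quad\text{for }e^{-K}n_i\le|u|\le n_i.\tag{5.6}$$
Let $D_i=\mathbb A(n_i/8,n_i/4)$ and $N_i=\sum_{D_i}G_c\gtrsim n_i^2Z(n_i)$. We work under $\mathbb P=\mathbf P^{x+\infty}\otimes\mathbf P^\emptyset$. Let $\mathsf C$ be the cluster of $x$ in $\mathbf j_1+\mathbf j_2$, and set $U_i=|\mathsf C\cap D_i|/N_i$.

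**Step 2: moments.** For a list $\mathbf u$ of even length $p$, the event $\mathbf u\subset\mathsf C$ implies $\mathcal F_{\mathbf u}$, taken in the whole graph. By (5.1),
$$\mathbb P[\mathcal F_{\mathbf u}]=\langle\sigma_x\sigma_{\mathbf u}\sigma(f)\rangle\langle\sigma_{\mathbf u}\rangle/\langle\sigma_x\sigma(f)\rangle.$$
The Gaussian inequality bounds this by a sum over pairs of pairings. Each pair forms cycles and one path from $x$ to $\infty$.

Sum over $\mathbf u$ in a set $E\subset D_i$. The result is at most $(Cp\Gamma)^p$, where $\Gamma$ bounds both $|E|\max_{u\in E}\langle\sigma_x\sigma_u\rangle$ and the Hilbert–Schmidt norm of the two-point function on the allowed pairs. We can take:

- $\Gamma=\ell^2N_i$ for $E=D_i$;
- $\Gamma=C\sqrt KN_i$ if the points are at mutual distances above $e^{-K}n_i$, by (5.6);
- $\Gamma=\ell^2e^{-2K}N_i$ if $E$ has diameter $O(e^{-K}n_i)$.

Use the third bound with $p=4$. Outside an event of probability $\ell^Ce^{-4K}$, every ball of radius $e^{-K}n_i$ contains at most $N_i$ points of $\mathsf C\cap D_i$. There are then at least $N_i^p(U_i-p)_+^p$ separated $p$-tuples. The second bound with $p=2K$ gives
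$$\mathbb P[\max_iU_i>\sqrt\Theta]\le e^{-2K}.\tag{5.7}$$

For $I\subset\{1,\dots,4m\}$ of even size at most $40k$, put
$$\Sigma_I=\prod_{i\in I}N_i^{-1}\sum_{\mathbf u\in\prod_ID_i}1_{\mathcal F_{\mathbf u}}\ \ge\ \prod_{i\in I}U_i .$$
Give the clusters independent uniform signs $\epsilon$. Then $\Sigma_I$ is the average over signs of $\prod_I(N_i^{-1}\sum_{D_i}\epsilon_u)$. Jensen's and Hölder's inequalities and the first bound give
$$\|\Sigma_I\|_{L^2(\mathbb P)}\le(Ck\ell^2)^{40k}\le e^{k^2}.\tag{5.8}$$

**Step 3: factorization.** Let $I\ne\emptyset$ be as above, and let $|F|\le1$ depend on $\mathbf j_1$ off $H$. We claim that
$$\mathbb E\Big[F\prod_{i\in I}U_i\Big]=\mathsf I^x_{\min I}\otimes\mathsf O_{\max I}[F]+O(q^{-1/2}).\tag{5.9}$$
Here $\mathsf I_i^x$ and $\mathsf O_i$ are the averages of $\mathbf P^{x+u}|_{\rm in}$ and $\mathbf P^{u+\infty}|_{\rm out}$ over $u\in D_i$, with weights $G_c(u)/N_i$.

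Tile $H$ by blocks. If all are good, (G1) shows that a single cluster in $H$ contains all crossings of all blocks. In that case $\mathbf u\subset\mathsf C$ is equivalent to $\mathcal F^H_{\mathbf u}$. By Lemma 5.1, (5.8) and Cauchy–Schwarz, we may replace the first event by the second.

Now apply (5.1) in $H$, which leaves $F$ unchanged. The second current acquires the sources $\mathbf u$. The event $\mathcal F_{\mathbf u}^H$ holds unless its backbone leaves $H$, which requires two crossings of an end annulus. Dropping this event leaves $\mathbf Z^{x+\mathbf u+\infty}[F]\langle\sigma_{\mathbf u}\rangle$.

Order $u_1,\dots,u_p$ by scale. Repeated use of Lemma 5.2 replaces the last expression by
$$\langle\sigma_x\sigma_{u_1}\rangle\langle\sigma_{u_1}\sigma_{u_2}\rangle\cdots\langle\sigma_{u_p}\sigma(f)\rangle\ \mathbf P^{x+u_1}|_{\rm in}\otimes\mathbf P^{u_p+\infty}|_{\rm out}[F].$$
The last two operations each cost $\ell^Cq^{-2}\mathcal W(x+\mathbf u+\infty)\mathcal W(\mathbf u)$. This product of pairing sums is at most $(Cp)^p\prod_In_i^{-2}$. So the total cost, after summing over $\mathbf u$ and dividing by $\prod N_i$, is at most $e^{k^2}q^{-2}$.

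Finally, telescoping the monotonicity in (K2) gives $\sum_{u\in D_i}|G_c(u-v)-G_c(u)|\lesssim|v|n_i$ for $|v|\le n_i$. Each link of the chain can therefore be replaced by $G_c(u_j)$, and the last link by $1$. This proves (5.9).

We can also make $\mathsf I_i^x$ independent of the environment. By Lemma 5.2, we may take $\mathbf P^{x+u}$ on the box of radius $n'=q^3n_i$. On this box, the symmetrized relative entropy between the laws at $\beta$ and $\beta_c$ is $\log(\beta/\beta_c)$ times the difference of the mean total currents. The mean total current is
$$\beta\langle\mathcal H\rangle+\beta\,\partial_\beta\log\langle\sigma_x\sigma_u\rangle.$$
The Gaussian inequality, (K2) and (K3) bound the entropy by $\ell^C(t^2n'^4+|t|n'^2)\le q^{-2}$. By Pinsker's inequality we may replace $\beta$ by $\beta_c$.

**Step 4: inclusion–exclusion.** Put $y_i=U_{2i-1}U_{2i}/\Theta$. With $e_j$ the elementary symmetric polynomials, define
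$$\Pi=\sum_{j=0}^{10k}(-1)^je_j(y_1,\dots,y_m),$$
and define $\Pi'$ in the same way from $y_{m+1},\dots,y_{2m}$. As polynomials in the $U_i$, each has coefficients of total absolute value at most $e^k$.

By (5.9) with $F=1$, the expectations of $\Pi$, $\Pi'$ and $\Pi\Pi'$ are within $O(e^{2k}q^{-1/2})$ of their values at $U\equiv1$. By Bonferroni's inequalities, the value of $\Pi$ there is at most
$$(1-1/\Theta)^m+k^{10k+1}/(10k+1)!\le2e^{-k}.$$
The same inequalities show that $\Pi,\Pi'\ge0$ when all $y_i\le1$. On the complementary event we use (5.7), (5.8) and Cauchy–Schwarz. We conclude that
$$\mathbb E\big|1-(1-\Pi)(1-\Pi')\big|\lesssim e^{-k}.$$

Every monomial of $(1-\Pi)(1-\Pi')$ has its smallest index in the first group and its largest in the second. By (5.9), the law weighted by this polynomial is within $O(e^{-k})$ of a product of two signed measures. The first is a fixed combination of the $\mathsf I_i^x$, the second is a fixed combination of the $\mathsf O_i$, and both have mass $1+O(e^{-k})$. Taking marginals shows that each is within $O(e^{-k})$ of a probability measure. Their normalized positive parts are the required $\mathsf I^x$ and $\mathsf O$. ∎

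### 5.4. Two arms

**Lemma 5.4.** *Let $r\le2^{-k^{20}}R$, with $L/r$ moderate. There is $\kappa_0\in[0,2]$ such that, for every environment, all $2^{-k^5}$-sources $f,g$, and each $i$,*
$$\big|\langle\sigma_0\sigma_{e_i}-\kappa_0\sigma(\varphi)^2;\sigma(f)\sigma(g)\rangle\big|\lesssim e^{-k}.$$

*Proof.* Write $\mathbf x=(x,y)\in\Lambda_r^2$, and let $\mathcal E$ denote an environment with its two sources. Let $P(\mathbf x,\mathcal E)$ be the probability of $x\not\leftrightarrow y$ under $\mathbf P^{x+\infty}\otimes\mathbf P^{y+\infty}$, where the two currents use $f$ and $g$ respectively. By (5.2),
$$\langle\sigma_x\sigma_y;\sigma(f)\sigma(g)\rangle=2P(\mathbf x,\mathcal E)+O(2^{-k^5}).$$

As a reference $\mathcal E_0$, take a very large box at $t=4^{-k^5}R^{-2}$, with $f=g=\chi^{-1}1_{\Lambda_R^c}$. Let $\bar P$ denote the average of $P$ over $\mathbf x\sim\varphi\otimes\varphi$. By (5.2) and Lemma 6.1(c), $\bar P(\mathcal E_0)=1-o(1)$. It suffices to prove
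$$|P(\mathbf x,\mathcal E)P(\mathbf x',\mathcal E')-P(\mathbf x,\mathcal E')P(\mathbf x',\mathcal E)|\lesssim e^{-k}.\tag{5.10}$$
Indeed, we can then take $\mathcal E'=\mathcal E_0$, average over $\mathbf x'$, and set $\kappa_0=P((0,e_1),\mathcal E_0)/\bar P(\mathcal E_0)$.

Place consecutive blocks $\mathbb B_0,\dots,\mathbb B_{2k+2}$ between $\Lambda_r$ and $\partial\Lambda_R$, made of annuli of ratio $2^{(2k)^{18}}$. Put $\Omega_j=\mathbb B_j\cup\mathbb B_{j+1}$, extending $\Omega_0$ to the whole inside and $\Omega_{2k+1}$ to the whole outside. Define events for the sum of the two currents:

- $E_0$: the points $x$ and $y$ are not connected in $\Omega_0$;
- $E_j$, for $1\le j\le2k$: there are two distinct crossing clusters in $\Omega_j$;
- $E_{2k+1}$: two distinct clusters in $\Omega_{2k+1}$ cross $\mathbb B_{2k+1}$.

If $x\not\leftrightarrow y$, then all $E_j$ hold. The converse is true when all blocks are good. To see this, let $\mathsf C_j$ be the cluster in $\Omega_j$ containing the crossing of the first backbone. By (G1), $E_j$ says that it differs from the corresponding cluster of the second backbone. A vertex of $\mathsf C_j$ on the boundary of $\Omega_j$ lies in a crossing cluster of a block. By (G1) again, it belongs to $\mathsf C_{j-1}$ or $\mathsf C_{j+1}$, in whose region it is an interior vertex. So $\bigcup_j\mathsf C_j$ is the whole cluster of $x$, and it does not contain $y$.

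Set $\tilde E_i=E_{2i-1}\cap E_{2i}$ for $1\le i\le k$. Apply Lemma 5.3, with $2k$ in place of $k$, across $\mathbb B_0$ and $\mathbb B_{2k+2}$. It shows that the probability of $\tilde E_i$ is independent of $(\mathbf x,\mathcal E)$ up to $O(e^{-2k})$. By comparison with $\mathcal E_0$, this probability is $1-o(1)$.

Realize each product in (5.10) with two independent copies. Let $\zeta_i$ indicate that $\tilde E_i$ fails in at least one copy, and expand $\prod_i(1-\zeta_i)$. If a term omits an index $i$, it factorizes across $\mathbb B_{2i}$ up to $O(e^{-2k})$, by Lemma 5.3. Its inner factor does not depend on $\mathcal E,\mathcal E'$. Its outer factor is symmetric in them and does not depend on $\mathbf x,\mathbf x'$. These terms therefore cancel in (5.10), up to a total of $O(2^ke^{-2k})$.

The remaining term is at most $\mathbb E\prod_{i\text{ odd}}\zeta_i$. By Lemma 5.3, this is at most $o(1)^{k/2}+O(ke^{-2k})$, which proves (5.10). ∎

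### 5.5. Completion of the proof

Choose $k\ge(\log M)^2$ and $R=2^{-k^6}L$, and let $r$ be as in Lemma 5.4. Set $\kappa=8\kappa_0$, so that $\mathcal R$ is the sum of the translates of $\mathcal R_0=\sum_i(\sigma_0\sigma_{e_i}-\kappa_0\sigma(\varphi)^2)$.

Take $\beta\in J_M$ and $0\le h\le ML^{-3}$. Let each of $f,g$ be either $L\delta_{\mathfrak g}$ or a nonnegative function on $\mathbb T$ with total mass at most $M^CL^2$ and values at most $ML^{-2}$ on $\Lambda_R$. Suppose that $\langle\sigma_u\sigma(f)\rangle_h$ and $\langle\sigma_u\sigma(g)\rangle_h$ are at most $M^C$, and oscillate by at most $M^C\sqrt{R/L}$, over $u\in\Lambda_R$. We claim that
$$|\langle\mathcal R_0;\sigma(f)\sigma(g)\rangle_h|\le M^Ce^{-k}.\tag{5.11}$$

Delete the ghost edges in $\Lambda_R$ and the parts of $f,g$ there. We have $\mathbf Z^A[\mathbf j_{v\mathfrak g}\ge1]\le h_v\langle\sigma_A\sigma_v\sigma_{\mathfrak g}\rangle$. By the Gaussian inequality and Lemma 6.1(b), the deletions therefore change each $\mathbf Z^{u+\infty}$ by at most $M^C(R/L)^2$ in total variation. The resulting graph is an environment, by Lemma 6.1(b). If $\langle\sigma_0\sigma(f)\rangle$ or $\langle\sigma_0\sigma(g)\rangle$ is below $e^{-k}$, (5.11) follows from the Gaussian inequality. Otherwise we normalize $f,g$ and apply Lemma 5.4.

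**(a)** Differentiate along $\vartheta h$ for $0\le\vartheta\le1$, and use (5.11) with $f=Lh$ and $g=L\delta_{\mathfrak g}$. Translating by $u\in\Lambda_R$ changes $h$ by at most $MRL^{-4}$. The Gaussian inequality turns this into the required oscillation bound.

**(b)** For $Q$, take $f=g=L^{-2}$. For $Y$, we must sum $\langle\mathcal R_0;\sigma(\varphi_z)^2\rangle_h$ over $z$.

If $|z|\le L/M^{10}$, the Griffiths and Gaussian inequalities bound the summand below by $-C(r+|z|)^{-4}$. These terms sum to at least $-C\log(L/r)$.

For the other $z$, take $f=g=L^2\varphi_z$. Telescoping the monotonicity in (K2) shows that the oscillation is at most $M^CR/L$ on average over $z$. So (5.11) applies to all but a fraction $\sqrt{R/L}$ of these $z$. For the exceptions, the summand is at most $M^CL^{-4}$ in absolute value. These $z$ contribute $o(1)$ in total.

**(c)** Consider $\langle\mathcal R\rangle_h-\langle\mathcal R\rangle_0$ for $h=L^{-3}\sum y_if_i$ and $y\in[0,1/n]^n$. The proof of (a) bounds it by $M^Ce^{-k}L^2$. Its derivatives of order $n+1$ in $y$ are at most $M^CL^2$. This follows from Lemma 6.1(b) and the bound
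$$0\le\langle\sigma_x\sigma_{x'};\sigma_A\rangle\le\sum_{u,v\in A}\langle\sigma_x\sigma_u\rangle\langle\sigma_{x'}\sigma_v\rangle\langle\sigma_{A-u-v}\rangle,$$
which is a consequence of the Gaussian inequality. A mixed finite difference with step $e^{-k/(n+1)}$ now proves (c). ∎

## 6. Supplementary lemmas and proofs

**Lemma 6.1.** *(a) On $\mathbb Z^4$, with $l=\log(1/t)$, we have $V_n(\mathbf x)\lesssim\exp(-c\operatorname{diam}(\mathbf x)\sqrt t/l)$ and $u_n\le l^Ct^{2-3n/2}$. For decoupled $\beta$, the torus $V_n$ and $\partial_\beta V_n$ are within $e^{-\ell^2}$ of the periodized ones.*

*(b) If $\beta\in J_M$ and $0\le h\le ML^{-3}$, then on $\mathbb T$*
$$\langle\sigma_u\rangle_h\le M^2/L,\qquad|\langle\sigma_u\sigma_v\rangle_h-G_c(u-v)|\le M^5L^{-2}.$$

*(c) There are $\delta_0\in(0,1)$ and $\bar\lambda=\bar\lambda_L$ such that $\lambda\le2\bar\lambda$ for $0<t\le L^{-3/2}$, with the following property. Put $\varepsilon=\ell^{-\delta_0}$. If $L/r$, $tL^2$ and $1/(tL^2)$ are moderate, then on $\mathbb Z^4$*
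$$\bar\lambda\|G*\varphi\|^2\le\varepsilon,\qquad\sum_zV_4(\varphi_z,\varphi_z,\delta_0,\delta_x)\le\varepsilon\,G*G(x)+e(x),$$
*where $\sum_x|e(x)|\le L^{-1/2}\chi^2$.*

*Proof.* (a) By FKG, $0\le\langle\sigma_A;\sigma_{A'}\rangle\le\sum_{u\in A,v\in A'}G(u-v)$. Split the points into two groups at distance at least $\operatorname{diam}(\mathbf x)/n$, and use (K3). This gives the decay.

By the Gaussian inequality, $V_n$ is at most a constant times the sum over pairings. Summing over diameters up to $l^4t^{-1/2}$ bounds $u_n$.

On the torus the same decay holds, by (K5). For points in $\Lambda_{L/10}$, adding the edges that leave $\Lambda_{L/4}$ changes each moment by at most $L^Ce^{-c\ell^4}$, on either graph. Derivatives in $\beta$ are sums of products of cumulants, so they are covered too.

(b) The Gaussian inequality gives $0\le\partial_\beta G\le8\|G\|^2$, and likewise for $G^L$. By the infrared bound, $\|G\|^2\lesssim l$ and $\|G^L\|^2\lesssim\ell+M^2$. In particular, $G_c-G\lesssim tl$. Compare both graphs with the decoupled point $t=ML^{-2}$. The field is handled by GHS, which gives $\langle\sigma_u\rangle_h\le\chi^L\max h$ and $\langle\sigma_u;\sigma_v\rangle_h\le G^L(u-v)$.

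(c) Let $n=\sqrt L$ and $\zeta=n^{-2}\sum_{\Lambda_n}G_c$, so that $1/\ell\lesssim\zeta\lesssim1$. By (K4) and (K2), $G_c*\varphi(x)\lesssim\zeta(r+|x|)^{-2}$. Hence $\|G*\varphi\|^2\le\zeta^2\ell^{o(1)}$.

Let $w_i^2$ be the sum of $G_c^2$ over the $i$th dyadic shell. For $2^j\le n$, (K4) and Cauchy–Schwarz give $\zeta\lesssim\sum_{i\le j}4^{i-j}w_i$. Squaring and summing over $j$ yields $\sum_{\Lambda_n}G_c^2\gtrsim\zeta^2\ell$. The same holds for $G$ when $t\le L^{-3/2}$, since $G_c-G\lesssim tl$.

So (K4) applies with the constant $\bar\lambda=C(\zeta^2\ell)^{-c}$, where we may assume $c<1$. Then $\bar\lambda\zeta^2\lesssim\ell^{-c}$, and we take $\delta_0=c/2$. For quadruples with two points within distance $n$, we use the ordinary tree bound. They contribute a relative amount $O(n^2/\chi)$ to $\lambda$, and $\ell^C(n^2/\chi+n^4/r^4)\chi^2$ to the sum of $e$. ∎

The last proof uses backbone weights in a field, following [AF, Pa].

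**Lemma 6.2.** *Let $\mu\sim\ell^{30}/L$, $|t|=o(\mu^2)$ and $B\asymp\mu^3/\ell$. If the magnetizations on $\mathbb T$ and $\mathbb Z^4$ are both $O(\mu)$, then they differ by $o(\mu)$.*

*Proof.* Work on $\mathbb T$ or on an arbitrarily large box. The magnetization is $\sum\rho(\gamma)$ over backbones from $0$ to $\mathfrak g$. Inspect the ghost edge first at each vertex. By (5.3), a trail that has just reached a new vertex can be ended at $\mathfrak g$ at the cost of a factor at least $\frac12\tanh B$. So, in any subgraph, such trails from a given vertex have total weight $O(\mu/B)$.

Let $\#\gamma$ be the number of lattice vertices visited. Cutting at the first visits to $j$ of them gives
$$\sum_\gamma\rho(\gamma)\binom{\#\gamma}j\le(C\mu/B)^j.$$
Thus backbones with $\#\gamma>\ell^4\mu^{-2}$ have weight at most $e^{-\ell^2}$.

A backbone reaching distance $L/4$ contains $cL\mu$ consecutive pieces, each moving a distance $1/\mu$. Either one piece is thin, or $\#\gamma\gtrsim\ell^{10}\mu^{-2}$. By (5.4), such backbones have total weight at most $2e^{-\ell^2}$.

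By (5.3), the weights of the other backbones increase when the graph is reduced to $\Lambda_{L/4}$. Together with Griffiths' inequality, this shows that both magnetizations are within $o(\mu)$ of the magnetization at the centre of that box. ∎
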